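\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CCC}{\mathcal{C}}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\KKK}{\mathcal{K}}
\newcommand{\LLL}{\mathcal{L}}
\newcommand{\MMM}{\mathcal{M}}
\newcommand{\QQQ}{\mathcal{Q}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Sp}{{\rm Sp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\var}{\operatorname{var}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Claim}[Theorem]{Claim}
\theoremstyle{remark}
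\newtheorem{Remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem*{Convention}{Convention}

\begin{document}
\title{The limit set of the Arnoux-Yoccoz Veech group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Veech group of the genus $3$ Arnoux-Yoccoz surface is of the first kind and has critical exponent larger than $1/2$. It is therefore an infinitely generated Veech group without parabolic elements.

More generally, the Veech group of every pseudo-Anosov diffeomorphism of a closed genus $2$ surface is of the first kind, whether or not its foliations are orientable. The same holds on every surface whose Teichm\"uller space has complex dimension at most $3$. The proof compares a count of lattice points with the growth of the Hodge norm along the Teichm\"uller disc. It also shows that every real cubic field is a trace field in genus $2$.
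\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For an Abelian differential in genus $2$, a single pseudo-Anosov diffeomorphism forces the Veech group to be large. McMullen~\cite{Mc2} proved that the group is then of the first kind, that is, its limit set is the whole circle. Lanneau and Nguyen~\cite{LN} extended this to three Prym loci, and Hubert and Schmidt~\cite{HS} obtained groups of the first kind by marking points on Veech surfaces. All these proofs produce a dense set of parabolic fixed points. This cannot be done for a general pseudo-Anosov diffeomorphism: if its trace field is not totally real, then its Veech group has no parabolic element (Hubert-Lanneau~\cite{HL}).

The classical example of this situation is the genus $3$ surface of Arnoux and Yoccoz~\cite{AY}, whose trace field is generated by the real root of $X^3-X^2-X-1$. Hubert, Lanneau and M\"oller~\cite{HLM} found by an explicit computation a second pseudo-Anosov diffeomorphism on this surface, and so proved that its Veech group is non-elementary. To our knowledge it has remained unknown what the limit set is, and whether the group is finitely generated. We answer both questions.

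\begin{Theorem}\label{thm:AY}
The Veech group of the genus $3$ Arnoux-Yoccoz surface is of the first kind and infinitely generated. Its critical exponent is strictly larger than $1/2$.
\end{Theorem}

As explained in~\cite{HLM}, the Arnoux-Yoccoz disc is also the disc of a quadratic differential in genus $2$. Our argument applies to all such discs. It removes the orientability assumption from McMullen's theorem.

\begin{Theorem}\label{thm:genus2}
Let $\phi$ be a pseudo-Anosov diffeomorphism of an oriented surface of genus $g$ with $n$ punctures, where $3g-3+n\leq 3$; for instance, of a closed surface of genus $2$. Then the Veech group of the Teichm\"uller disc stabilized by $\phi$ is of the first kind. In particular it is either a lattice or infinitely generated.
\end{Theorem}

A pseudo-Anosov diffeomorphism is called \emph{lonely} if it generates a subgroup of finite index in its affine group. Lonely diffeomorphisms are conjectured to exist and even to be generic (\cite[Conjecture~1.1]{LRRSV}, see also~\cite{HMSZ}). By Theorem~\ref{thm:genus2} there are none when $3g-3+n\leq3$.

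Both theorems rest on an algebraic criterion. Let $\LLL\subset\HHH(2,2)$ and $\LLL'\subset\HHH(2,2,2)$ be the loci of orientation double covers of the strata $\QQQ(1,1,-1^6)$ and $\QQQ(1,1,1,-1^3)$. The Arnoux-Yoccoz surface lies in $\LLL$ (\cite[Lemma~2.1]{HLM}). For $(X,\omega)$ in $\LLL$ or in $\HHH^{odd}(4)$ we put $H=H^1(X,\R)$. For $(X,\omega)$ in $\LLL'$ we let $H$ be the part of $H^1(X,\R)$ which is anti-invariant under the covering involution. In each case $H$ is a symplectic space of dimension $6$ defined over $\Q$. It contains the \emph{tautological plane} $P$, spanned by $\Re\omega$ and $\Im\omega$.

\begin{Theorem}\label{thm:criterion}
Let $(X,\omega)$ belong to $\LLL$, $\LLL'$ or $\HHH^{odd}(4)$. The following are equivalent.
\begin{enumerate}
\item The Veech group $\SL(X,\omega)$ contains a hyperbolic element.
\item There are a rational self-adjoint endomorphism $T$ of $H$ and $\mu\in\R$ such that $P=\ker(T-\mu)$.
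\item The Veech group $\SL(X,\omega)$ is of the first kind.
\end{enumerate}
When they hold, the critical exponent of $\SL(X,\omega)$ is larger than $1/2$, and larger than $11/20$ in the case of $\HHH^{odd}(4)$.
\end{Theorem}

We stress that $T$ is not required to respect the Hodge decomposition. Condition (2) only concerns the periods of $\omega$ and is easy to fulfil, so the theorem also constructs pseudo-Anosov diffeomorphisms.

\begin{Corollary}\label{cor:fields}
Every number field $K\subset\R$ of degree at most $3$ is the trace field of a pseudo-Anosov diffeomorphism in genus $2$. The quadratic differentials stabilized by such a diffeomorphism are dense in $\QQQ(1,1,1,1)$. If $K$ is not totally real, their Veech groups are infinitely generated and contain no parabolic element.
\end{Corollary}

\begin{proof}
We may work in $\LLL$, since $\LLL$ and $\QQQ(1,1,1,1)$ are both identified with $\QQQ(1,1,-1^6)$ by double covers (\cite{La,HLM}). Consider the cubic algebra $\mathcal A=K\times\Q^{3-[K:\Q]}$. The space $\mathcal A^2$ with the form $\tr_{\mathcal A/\Q}\circ\det$ is symplectic, hence isomorphic to $H_\Q$. Multiplication by a generator of $\mathcal A$ is self-adjoint and has a real eigenplane $P_0$ whose eigenvalue generates $K$. The group $\Sp(H_\Q)$ is dense in $\Sp(H)$, which is transitive on pairs of vectors with a given non-zero intersection number. As periods are local coordinates, the surfaces whose tautological plane lies in $\Sp(H_\Q)\cdot P_0$ are dense in $\LLL$. By Theorem~\ref{thm:criterion} each of them has an affine pseudo-Anosov diffeomorphism $\phi$.

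For any pair $(T,\mu)$ as in (2), the field of definition of $P$ is $\Q(\mu)$. Lemma~\ref{lm:T} below thus gives $\Q(\tr D\phi)=K$. The last assertion follows from~\cite{HL}, because a finitely generated Veech group of the first kind is a non-cocompact lattice.
\end{proof}

Let us outline the proof of Theorem~\ref{thm:criterion}. We attach to each point of the disc a number $N$ which measures the distortion of the Hodge norm. Under assumption (2), the points with $N\leq R$ lying over a compact part of the moduli space fill an area $O(R^3)$ \emph{in the quotient by the Veech group} (Section~\ref{sec:count}). \emph{In the disc itself} they are more numerous than this, near every boundary point (Sections~\ref{sec:sub} and~\ref{sec:limit}). Hence many of them are identified by the Veech group. For $\LLL$ the average growth of $N$ gives exactly the exponent $3$, and the excess has to come from the fluctuations of $N$.

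The method does not reach $\HHH^{hyp}(4)$ (see Remark~\ref{rk:hyp}), and we prove nothing about the Arnoux-Yoccoz surfaces of genus at least $4$.

\section{Background}

\subsection{Veech groups and limit sets}

We write $G=\SL_2(\R)$. The Veech group $\SL(X,\omega)$ is the stabilizer of $(X,\omega)$ in $G$, or equivalently the group of derivatives of affine diffeomorphisms. It is discrete and never cocompact. On a punctured surface, affine diffeomorphisms are required to preserve the set of punctures. The trace field of an affine pseudo-Anosov diffeomorphism $\phi$ is $\Q(\tr D\phi)$.

We give the upper half plane $\HH$ the metric $d$ of curvature $-1$ and its area measure $\nu$. We put $r(z)=d(i,z)$ and $B_R=\{r\leq R\}$. The \emph{critical exponent} $\delta(\Gamma)$ of a Fuchsian group is the abscissa of convergence of $\sum_{\gamma\in\Gamma}e^{-\sigma r(\gamma i)}$. A \emph{half disc} is the intersection of $\HH$ with a Euclidean disc centered on $\R$. If $\Gamma$ is not of the first kind, some half disc is disjoint from all its images under $\Gamma\setminus\{1\}$. If $\Gamma$ is of the first kind and finitely generated, it is a lattice.

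\subsection{Three loci of dimension six}

Let $\MMM$ be one of $\LLL$, $\LLL'$ and $\HHH^{odd}(4)$, and let $\MMM_1$ be its subset of surfaces of area one. It is closed and $G$-invariant in its stratum. We set
$$
\kappa=\tfrac23\ \text{ for } \LLL \text{ and } \LLL',\qquad \kappa=\tfrac35\ \text{ for }\HHH^{odd}(4),\qquad \delta_0=1-\tfrac{3\kappa}4 .
$$
Thus $\delta_0$ is $1/2$ or $11/20$.

For $\LLL$ and $\LLL'$ the covering involution fixes each zero of $\omega$. It is the only holomorphic involution to do so, because the stabilizer of a point in ${\rm Aut}(X)$ is cyclic. Hence it commutes with all affine diffeomorphisms. Moreover every relative period of $\omega$ is half of an absolute period. In all three cases the class $[\omega]\in H\otimes\C$ is a local coordinate on the space of marked surfaces of $\MMM$ (see~\cite{KZ,La}). We write $H_\Z=H\cap H^1(X,\Z)$, and $H=P\oplus W$ where $W$ is the symplectic complement of $P$.

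The implication (1)$\Rightarrow$(2) is an observation of McMullen.

\begin{Lemma}\label{lm:T}
If $\phi$ is an affine pseudo-Anosov diffeomorphism, then $T=\phi^*+(\phi^*)^{-1}$ is a rational self-adjoint endomorphism of $H$ and $P=\ker(T-\tr D\phi)$.
\end{Lemma}

\begin{proof}
The map $\phi^*$ is integral and symplectic. Its eigenvalues on $P$ are those of $D\phi$, and they are simple eigenvalues on $H^1(X,\R)$ by \cite[Theorem~5.3]{Mc1}.
\end{proof}

\subsection{The Hodge norm along a disc}

Fix $x=(X,\omega)\in\MMM_1$. For $z\in\HH$ let $(X_z,\omega_z)$ be the translation surface defined on the same underlying surface by
$$\omega_z=\Re\omega+z\Im\omega .$$
It has area $\Im z$. Rescaled to area one, it becomes
$$
x_z=p_z\cdot x,\qquad p_z=\frac1{\sqrt{\Im z}}\begin{pmatrix}1&\Re z\\0&\Im z\end{pmatrix}.
$$
Note that $p_\zeta p_z=p_{\Re z+\zeta\Im z}$. The map $z\mapsto\SO(2)p_z$ identifies $\HH$ with $\SO(2)\backslash G$. Through it the Veech group acts on $\HH$ as a Fuchsian group $\Gamma$, and this action is conjugate to the usual one by an isometry. For $\KKK\subset\MMM_1$ we put $\HH_\KKK=\{z: x_z\in\KKK\}$.

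The decomposition $H=P\oplus W$ does not depend on $z$ and is orthogonal for the Hodge norm $\|\cdot\|_z$ of $X_z$. The planes $V_z=H^{1,0}(X_z)\cap W_\C$ vary holomorphically. By the Cartan decomposition of $\Sp(W)$, for each $z$ there are a symplectic basis $a_1,b_1,a_2,b_2$ of $W$ and numbers $s_1,s_2\geq0$ such that $V_i$ is spanned by the vectors $a_k+ib_k$ and $V_z$ by the vectors $e^{-s_k}a_k+ie^{s_k}b_k$. We define
$$N(z)=\cosh s_1\cosh s_2 .$$
Let $\xi_0$ be the linear form on $\wedge^2W_\C$ given by the Hodge inner product, at the point $i$, with a unit vector of $\wedge^2V_i$.

\begin{Lemma}\label{lm:hodge}
\begin{enumerate}
\item For $v\in\wedge^2V_z$ one has $|\xi_0(v)|=N(z)\|v\|_z$.
\item On $\wedge^2W_\C$ and on its dual, $\|\cdot\|_z\leq4N(z)\|\cdot\|_i$.
\item One has $1\leq N(z)\leq e^{r(z)}$ and $N(z')\leq4e^{d(z,z')}N(z)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The basis $(a_k,b_k)$ is orthonormal at $i$, and $(e^{-s_k}a_k,e^{s_k}b_k)$ is orthonormal at $z$. This gives (1). It also shows that the best constant in (2) is $e^{s_1+s_2}$, which lies between $N(z)$ and $4N(z)$. Finally the identity $X_z\to X_{z'}$ is quasiconformal with dilatation $e^{d(z,z')}$. So it changes the Hodge norm on $W$ by a factor at most $e^{d(z,z')/2}$, and (3) follows.
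\end{proof}

\subsection{Orbit closures and recurrence}

We use two facts about the action of $G$. The first is due to Eskin, Mirzakhani and Mohammadi \cite[Theorem~2.1]{EMM}.

\begin{Theorem}\label{thm:EMM}
The orbits of a translation surface under $G$ and under its upper triangular subgroup have the same closure.
\end{Theorem}

The second is due to Eskin-Masur~\cite{EM} and Athreya~\cite{At}. We take the formulation from \cite[Proposition~2.13]{EMM}, applied to the empty submanifold.

\begin{Theorem}\label{thm:rec}
There are constants $f_0>0$, $\tau>1$ and an $\SO(2)$-invariant function $f:\MMM_1\to[1,\infty)$ with the following properties. The function $f$ is bounded on compact sets and its sublevel sets are relatively compact. For all $x$ and $z$, the mean of $z'\mapsto f(x_{z'})$ on any circle of center $z$ and radius at least $\tau-1$ is at most $f(x_z)/2+f_0$.
\end{Theorem}

If $f(x)>4f_0$, some point of the disc at distance $\tau$ from $x$ therefore satisfies $f\leq\frac34f(x)$. After $O(1+\log f(x))$ such moves we reach the set $\{f\leq4f_0\}$. Each move changes the length $\ell$ of the shortest saddle connection by a bounded factor. Hence
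\begin{equation}\label{eq:systole}
\log(1/\ell)\leq Cf\qquad\text{on }\MMM_1 .
\end{equation}

\begin{Convention}
The surface $x$ stays fixed until the end of Section~\ref{sec:limit}. The letter $C$ and the symbol $O$ denote constants which may depend on $x$ and on the other fixed data, but not on $z$, $R$ or $n$.
\end{Convention}

\section{Counting surfaces in the disc}\label{sec:count}

In this section we assume that condition (2) of Theorem~\ref{thm:criterion} holds with $\mu$ \emph{irrational}. Let $\Omega$ be the conjugacy class of $T$ under $\Sp(H)$, and let $\Lambda\subset\Sp(H)$ be the stabilizer of $H_\Z$. Fix a norm on ${\rm End}(H)$. For a compact set $\CCC$ of symplectic planes of $H$ and $R\geq1$, put
$$\Omega(\CCC,R)=\{T'\in\Omega:\ \ker(T'-\mu)\in\CCC,\ \|T'\|\leq R\}.$$
The next lemma uses the classical unfolding argument, as in~\cite{DRS,EMc}. Since only an upper bound is needed, no equidistribution is involved.

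\begin{Lemma}\label{lm:lattice}
The set $\Omega(\CCC,R)$ contains $O(R^3)$ conjugates of $T$ under $\Lambda$.
\end{Lemma}

\begin{proof}
We first describe the centralizer $Z_T$ of $T$ in $\Sp(H)$. The generalized eigenspaces of a self-adjoint map are symplectic and mutually orthogonal. As $T$ preserves $W$, the generalized eigenspace of $\mu$ is $P$. That of a Galois conjugate $\mu'\neq\mu$ is then a plane too, and there remains a third plane, with eigenvalue $\mu''$. A self-adjoint map of a symplectic plane is scalar. So $Z_T$ is the group of real points of a $\Q$-group isomorphic to $(\SL_2)^3$ over $\C$. By the theorem of Borel and Harish-Chandra~\cite{BH}, $Z_T\cap\Lambda$ is a lattice in $Z_T$. In particular $\Omega=\Sp(H)/Z_T$ has an invariant measure.

We claim that $\Omega(\CCC,R)$ has measure $O(R^3)$. The measure disintegrates along the map $T'\mapsto\ker(T'-\mu)$ to $\Sp(H)/(\Sp(P)\times\Sp(W))$, all these groups being unimodular. As $\CCC$ is compact, it suffices to treat the fiber over $P$. This fiber is the $\Sp(W)$-orbit of the traceless part $T_0$ of $T|_W$. In a symplectic basis the traceless self-adjoint maps of $W$ are the matrices
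$$
T'_0=\begin{pmatrix}M&bI'\\cI'&M^t\end{pmatrix},\qquad \tr M=0,\quad b,c\in\R,\quad I'=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
$$
They form a space of dimension $5$, on which the invariant form $\tr(T_0'^2)=2\tr M^2-4bc$ has signature $(3,2)$. The orbit of $T_0$ has dimension $10-6=4$. It is therefore open in a quadric
$$\{(y,y')\in\R^3\times\R^2:\ |y|^2-|y'|^2=(\mu'-\mu'')^2\}.$$
The invariant measure on this quadric is a multiple of $dy\,d(\arg y')$. It gives mass $O(R^3)$ to a ball of radius $R$, which proves the claim.

Let $\mathcal U$ be a compact neighborhood of the identity in $\Sp(H)$. The set $\Omega'=\mathcal U\cdot\Omega(\CCC,R)$ lies in $\Omega(\CCC',CR)$ for a compact set $\CCC'$, so it has measure $O(R^3)$. Unfolding gives
$$
\int_{\Sp(H)/\Lambda}\#(g\Lambda\cdot T\cap\Omega')\,dg={\rm vol}\big(Z_T/(Z_T\cap\Lambda)\big)\,{\rm vol}(\Omega')=O(R^3).
$$
On the image of $\mathcal U$ the integrand is at least $\#(\Lambda\cdot T\cap\Omega(\CCC,R))$.
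\end{proof}

\begin{Lemma}\label{lm:area}
Let $\KKK\subset\MMM_1$ be compact. The image of $\{z\in\HH_\KKK:N(z)\leq R\}$ in $\HH/\Gamma$ has area $O(R^3)$.
\end{Lemma}

\begin{proof}
Let $Y$ be the set of rotations of the surfaces $x_z$ with $z\in\HH_\KKK$ and $N(z)\leq R$. We have to bound the Haar measure of $Y$ in $G\cdot x=G/\SL(X,\omega)$.

Since $T$ is self-adjoint, $\langle T\cdot,\cdot\rangle$ is an alternating form on $W$. By Lemma~\ref{lm:hodge}(2) its Hodge norm at $z$ is $O(N(z))$. The intersection form identifies $W$ isometrically with its dual, and $T$ is scalar on $P$. Hence $\|T\|_z=O(N(z))$.

Let $G_0$ be a compact neighborhood of the identity in $G$. Cover $\SO(2)\KKK$ by the images of finitely many small, relatively compact open sets $\mathcal O$ of marked surfaces. Because periods are local coordinates, we can choose them such that two surfaces of $\mathcal O$ with the same tautological plane differ by an element of $G_0$.

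Lift each $y\in Y$ to one of the sets $\mathcal O$. The marking of this lift and the marking coming from $x$ differ on $H$ by some $\gamma\in\Lambda$. Put $T_y=\gamma T\gamma^{-1}$. Then $\ker(T_y-\mu)$ is the tautological plane of the lift. Hodge norms are uniformly equivalent on $\mathcal O$, so $T_y\in\Omega(\CCC,CR)$ for a fixed compact set $\CCC$. By Lemma~\ref{lm:lattice} there are $O(R^3)$ pairs $(\mathcal O,T_y)$. The surfaces giving the same pair lie in a set $G_0\cdot y$, whose measure is at most that of $G_0$.
\end{proof}

We will apply the count in the following form.

\begin{Lemma}\label{lm:conv}
Let $\KKK\subset\MMM_1$ be compact and let $U$ be a half disc. The integral
\begin{equation}\label{eq:I}
I(U,\KKK,\sigma)=\int_{U\cap\HH_\KKK}e^{-\sigma r}N^{-3/2}\,d\nu
\end{equation}
is finite in each of the following cases:
\begin{enumerate}
\item $\sigma>1/2$ and $U$ is disjoint from its images under $\Gamma\setminus\{1\}$;
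\item $\sigma>\max(\delta(\Gamma),1/2)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $R\geq 1$ let $\chi$ be equal to $e^{-r/2}$ on $U\cap B_R$ and to $0$ elsewhere. Define $N_*$ on $\HH/\Gamma$ as the minimum of $N$ over the preimages lying in $\HH_\KKK\cap B_R$, with $N_*=\infty$ if there are none. Its finite values lie in $[1,e^R]$. By Lemma~\ref{lm:area} each set $\{e^k\leq N_*<e^{k+1}\}$ contributes $O(1)$ to the integral of $N_*^{-3}$, so this integral is $O(R)$. We apply the Cauchy-Schwarz inequality on $\HH/\Gamma$ to $N_*^{-3/2}$ and $\sum_\gamma\chi\circ\gamma$, and get
\begin{equation}\label{eq:CS}
\Big(\int_{\HH_\KKK}\chi N^{-3/2}d\nu\Big)^2\leq CR\sum_{\gamma\in\Gamma}\int_\HH\chi(z)\chi(\gamma z)\,d\nu(z).
\end{equation}

In case (1) only $\gamma=1$ contributes, and the right hand side is $O(R^2)$.

In case (2), put $t=r(\gamma i)$. The term of $\gamma$ vanishes unless $t\leq2R$. To bound it we replace $U$ by $\HH$, and rotate about $i$ so that $\gamma^{-1}i=ie^t$. Then $r(\gamma z)\geq t-\log\Im z$, so that $\chi(\gamma z)\leq e^{-t/2}(\Im z)^{1/2}$. The mean of $(\Im z)^{1/2}$ on the circle of center $i$ and radius $\rho$ is Harish-Chandra's spherical function, which is $O((1+\rho)e^{-\rho/2})$. The term of $\gamma$ is thus $O(R^2e^{-t/2})$, uniformly in $\gamma$. Choose $\sigma'$ with $\max(\delta(\Gamma),1/2)<\sigma'<\sigma$. Since $\sum_\gamma e^{-\sigma't}$ converges, the right hand side of \eqref{eq:CS} is $O(R^3e^{(2\sigma'-1)R})$.

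In both cases $\int_{\HH_\KKK}\chi N^{-3/2}d\nu=O(e^{(\sigma''-1/2)R})$ for some $\sigma''<\sigma$. We conclude by summing over the annuli $B_R\setminus B_{R-1}$.
\end{proof}

\section{A subharmonic function on the disc}\label{sec:sub}

In this section $x\in\MMM_1$ is arbitrary. We express $N$ through the Taylor coefficients of holomorphic forms at the zeros of $\omega$. On Teichm\"uller curves these coefficients give the Weierstrass filtration of Yu and Zuo~\cite{YZ}. For $\LLL$ and $\HHH^{odd}(4)$ the number $1+\kappa$ is the non-varying sum of Lyapunov exponents found there and in Chen-M\"oller~\cite{CM}.

\subsection{Evaluating forms at the zeros}

At a zero of order $k$, choose a coordinate $w$ vanishing there with $\omega=d(w^{k+1})$. It is unique up to a root of unity. Let $\alpha$ be a holomorphic form with class in $H_\C$, and expand it as $(c_0+c_1w+\cdots)dw$. For $\LLL$ and $\LLL'$ let $j(\alpha)$ be the list of the coefficients $c_0$ at the two, respectively three, zeros. For $\HHH^{odd}(4)$ let $j(\alpha)=(c_0,c_1)$. This defines a linear map $j$ to $\C^m$, where $m$ is $2$ or $3$.

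\begin{Lemma}
The kernel of $j$ is $\C\omega$.
\end{Lemma}

\begin{proof}
An anti-invariant form has even order at a fixed point of the involution. So for $\LLL$ and $\LLL'$, if $j(\alpha)=0$ then $\alpha/\omega$ is holomorphic, hence constant. For $\HHH^{odd}(4)$, with zero $p$, the kernel has dimension $h^0(K_X-2p)=h^0(2p)$. This number is odd by definition of the component, and it is at most $2$.
\end{proof}

Consequently $j$ is injective on $V=H^{1,0}(X)\cap W_\C$, and
$$J=\wedge^2j:\ \wedge^2V\longrightarrow\wedge^2\C^m$$
is a non-zero linear map on a line. Other choices of coordinates $w$, or of a labelling of the zeros, only permute the components of $J$ and multiply them by roots of unity. The norm $E(x)$ of $J$ with respect to the Hodge norm is thus a positive continuous function on $\MMM_1$.

If $\omega$ is multiplied by $c$, then $c_l$ is multiplied by $c^{-(l+1)/(k+1)}$. As $\frac13+\frac13=\frac23$ and $\frac15+\frac25=\frac35$, we obtain
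\begin{equation}\label{eq:weight}
J_{(X,c\omega)}=c^{-\kappa}J_{(X,\omega)} .
\end{equation}
The disc $|w|^{k+1}<\ell/2$ is embedded in $X$, so $|c_l|\leq C\ell^{-(l+1)/(k+1)}\|\alpha\|$. Hence $E\leq C\ell^{-\kappa}$, and \eqref{eq:systole} gives
\begin{equation}\label{eq:Ebound}
\log E\leq Cf\qquad\text{on }\MMM_1 .
\end{equation}

Let $J_z$ be the map attached to $(X_z,\omega_z)$. These surfaces form a holomorphic family over $\HH$, and we choose the coordinates $w$ holomorphically in $z$. By Lemma~\ref{lm:hodge}(1) the formula
$$F(z)=J_z(v)/\xi_0(v),\qquad v\in\wedge^2V_z\setminus\{0\},$$
defines a holomorphic map $F:\HH\to\wedge^2\C^m\setminus\{0\}$. The function $u=\log\|F\|$ is therefore smooth and subharmonic. By \eqref{eq:weight} and Lemma~\ref{lm:hodge}(1),
\begin{equation}\label{eq:u}
u(z)=-\log N(z)-\frac\kappa2\log\Im z+\log E(x_z).
\end{equation}

\subsection{Uniform oscillation}

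Let $A(z,\cdot)$ be the normalized area measure on the annulus $D(z)=\{z':\tau-1<d(z,z')<\tau\}$, and let $A$ also denote the corresponding averaging operator. The next lemma holds because $\kappa$ is not an integer.

\begin{Lemma}\label{lm:osc}
For every compact set $\KKK_0\subset\MMM_1$ there are $C_0,v_0>0$ such that, for all $z\in\HH_{\KKK_0}$,
$$
\sup_{D(z)}|u-Au(z)|\leq C_0\qquad\text{and}\qquad\int\big(u(z')-Au(z)\big)^2A(z,dz')\geq v_0 .
$$
\end{Lemma}

\begin{proof}
Put $F^z(\zeta)=F(\Re z+\zeta\Im z)/\|F(z)\|$. By \eqref{eq:u}, Lemma~\ref{lm:hodge}(3) and the continuity of $\log E$, the functions $\log\|F^z\|$ are bounded on each compact subset of $\HH$, uniformly for $z\in\HH_{\KKK_0}$. This gives the first inequality. It also shows that these maps $F^z$ form a normal family.

Let $\mathcal Z\subset\MMM_1$ be the set of limits of sequences $x_{z_n}$ such that $F^{z_n}$ converges locally uniformly to a constant. Suppose that the second inequality fails for every $v_0>0$. Then some limit of the normal family has constant norm on $D(i)$. A holomorphic map with constant norm on an open set is constant, so $\mathcal Z$ is not empty.

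\begin{Claim}
Let $x'\in\mathcal Z$, and denote by primes the objects attached to the disc of $x'$. There are a vector $c\in\wedge^2\C^m$ and a linear form $\xi$ on $\wedge^2W'_\C$ such that $J'_\zeta(v)=\xi(v)c$ for all $\zeta\in\HH$ and $v\in\wedge^2V'_\zeta$.
\end{Claim}

\begin{proof}[Proof of the Claim]
Take a sequence $z_n$ as in the definition of $\mathcal Z$. Let $J^n_\zeta$ and $V^n_\zeta$ be attached to the disc based at $x_{z_n}$. By \eqref{eq:weight},
$$J^n_\zeta(v)=\xi_n(v)F^{z_n}(\zeta)\qquad(v\in\wedge^2V^n_\zeta),$$
where $\xi_n$ is a multiple of $\xi_0$. Taking $\zeta=i$, we see that $\xi_n$ has norm $E(x_{z_n})$ on the line $\wedge^2V_{z_n}$. By Lemma~\ref{lm:hodge}(1) and (2) it follows that $\|\xi_n\|_{z_n}\leq4E(x_{z_n})$ on the whole space $\wedge^2W_\C$. Now identify the cohomology of $x_{z_n}$ with that of $x'$ by a chart around $x'$. Then the forms $\xi_n$ are bounded. Along a subsequence they converge, and so do the choices of labels and coordinates at the zeros. The identity passes to the limit.
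\end{proof}

The set $\mathcal Z$ is closed, by a diagonal argument. It is invariant under the matrices $p_\zeta$, because $p_\zeta x_z=x_{\Re z+\zeta\Im z}$. Fix $x'\in\mathcal Z$. By Theorem~\ref{thm:EMM}, for every $\theta$ one of the surfaces $\pm e^{i\theta}x'$ lies in $\mathcal Z$. A direct computation gives
$$
\Re(e^{i\theta}\omega')+\zeta\Im(e^{i\theta}\omega')=\frac{\omega'_z}{\cos\theta-z\sin\theta},\qquad z=\frac{\zeta\cos\theta-\sin\theta}{\zeta\sin\theta+\cos\theta}.
$$
So the Claim and \eqref{eq:weight} provide, for each $\theta\in(0,\pi)$, a vector $c_\theta$ and a form $\xi_\theta$ with
$$(z-\cot\theta)^\kappa J'_z(v)=\xi_\theta(v)c_\theta\qquad(z\in\HH,\ v\in\wedge^2V'_z).$$
On a small open set, choose $v(z)\in\wedge^2V'_z$ such that a fixed component of $J'_z(v(z))$ equals $1$. Then all the functions $(z-\cot\theta)^\kappa$ are linear combinations of the six coordinates of $v(z)$ in $\wedge^2W'_\C$. But these functions are linearly independent. Indeed a relation would extend to $\HH$, and the derivative of each function blows up at its own point $\cot\theta$, where the others are regular. This is a contradiction.
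\end{proof}

\section{Limit set of the Veech group}\label{sec:limit}

The main step of this section is the following counterpart of Lemma~\ref{lm:conv}.

\begin{Theorem}\label{thm:div}
There are a compact set $\KKK\subset\MMM_1$ and $\sigma>\delta_0$ such that $I(U,\KKK,\sigma)=\infty$ for every half disc $U$.
\end{Theorem}

The proof is a change of measure, as in lower bounds for large deviations. We bias a random walk on $\HH$ by a small amount $s$ towards large values of $u$. Each visit to a fixed compact set raises the mean of $u$ by an amount of order $s$, and costs an entropy of order $s^2$.

\subsection{A biased random walk}

Let $\KKK_0$ be the closure of $\{f\leq14f_0\}$, and let $C_0,v_0$ be given by Lemma~\ref{lm:osc}. Put $h_z(z')=u(z')-Au(z)$ if $z\in\HH_{\KKK_0}$, and $h_z=0$ otherwise. Put $\var(z)=\int h_z^2\,A(z,dz')$.

By homogeneity, $A$ multiplies the function $(\Im z)^{1/2}$ by a constant $\beta$. As $\Im z$ is harmonic, $\beta<1$ by strict concavity of the square root. Fix $s\in(0,1/2]$ with
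$$sC_0\leq1/2\qquad\text{and}\qquad\beta':=(1+sC_0)\beta<1 .$$
Since $h_z$ has mean zero,
$$Q(z,dz')=(1+sh_z(z'))\,A(z,dz')$$
is a Markov kernel. We consider paths $z_0,z_1,\dots$ from a given point $z_0$. We write $\E_A$ and $\E_Q$ for the expectations under the two kernels.

\begin{Lemma}\label{lm:walk}
Let $\Theta_n=\sum_{k<n}\E_Q\var(z_k)$, and let $L_n=\prod_{k<n}(1+sh_{z_k}(z_{k+1}))$ be the density of the $Q$-walk with respect to the $A$-walk up to time $n$.
\begin{enumerate}
\item For large $n$, $\E_Qf(x_{z_n})\leq7f_0$ and $\Theta_n\geq v_0n/3$.
\item For all $n$, $\E_Qu(z_n)\geq u(z_0)+s\Theta_n$ and $\E_Q\log L_n\leq s^2\Theta_n$.
\item For all $n$, $\E_Q|z_n-z_0|^{1/2}\leq e^{\tau/2}(1-\beta')^{-1}(\Im z_0)^{1/2}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
As $Q\leq\frac32A$, Theorem~\ref{thm:rec} gives $\E_Qf(x_{z_{n+1}})\leq\frac34\E_Qf(x_{z_n})+\frac32f_0$. The upper limit of these expectations is thus at most $6f_0$. By Markov's inequality $z_n\in\HH_{\KKK_0}$ with probability at least $1/2$ for large $n$. This proves (1).

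Since $u$ is subharmonic, $Qu=Au+s\var\geq u+s\var$. Moreover
$$\int\log(1+sh_z)\,Q(z,dz')\leq\int sh_z(1+sh_z)\,A(z,dz')=s^2\var(z).$$
Summing over the steps gives (2).

Finally $\E_Q(\Im z_k)^{1/2}\leq\beta'^k(\Im z_0)^{1/2}$ and $|z_{k+1}-z_k|\leq e^\tau\Im z_k$. The square root is subadditive, so (3) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:div}]
Let $\eta=sv_0/(3\tau)$ and let $\KKK$ be the closure of $\{f\leq14f_0/\eta\}$. Given $U$, put $U'=U\cap\HH_\KKK$. By Lemma~\ref{lm:walk}(3) we can choose $z_0$ so close to the center of $U$ that, for every $n$, the $Q$-probability of $z_n\notin U$ is at most $\eta/2$. By Lemma~\ref{lm:walk}(1), the $Q$-probability of $z_n\notin U'$ is then at most $\eta$ for large $n$.

Consider the function
$$\psi(z)=-\frac32\log N(z)-\frac{3\kappa}4\log\Im z=\frac32\big(u(z)-\log E(x_z)\big).$$
Lemma~\ref{lm:walk} and \eqref{eq:Ebound} give $\E_Q\psi(z_n)\geq\frac32s\Theta_n-O(1)$. Since $N\geq1$ and $\kappa\leq2/3$, we also have $\psi(z_n)\leq r(z_n)/2\leq\tau n/2+O(1)$. Let $\psi'$ be equal to $\psi$ on $U'$ and to $0$ elsewhere. Then
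$$\E_Q\psi'(z_n)\geq\tfrac32s\Theta_n-\tfrac12\eta\tau n-O(1)=\tfrac32s\Theta_n-\tfrac16sv_0n-O(1).$$
By Jensen's inequality, Lemma~\ref{lm:walk} and $s\leq1/2$,
\begin{equation}\label{eq:jensen}
\log\E_Ae^{\psi'(z_n)}=\log\E_Q\frac{e^{\psi'(z_n)}}{L_n}\geq\E_Q\psi'(z_n)-s^2\Theta_n\geq\tfrac16sv_0n-O(1).
\end{equation}

For the $A$-walk, the law of $z_n$ has density at most $Ce^{-r}$ with respect to $\nu$. Indeed, the density at $z$ is at most a constant times the probability that $d(z_{n-1},z)<\tau$. The law of $z_{n-1}$ is invariant under rotations about $z_0$, and the ball of center $z$ and radius $\tau$ is seen from $z_0$ under an angle $O(e^{-d(z_0,z)})$.

The law of $z_n$ is supported in $B_{R_n}$, where $R_n=\tau n+r(z_0)$. As $e^\psi\leq e^{3\kappa r/4}N^{-3/2}$, we get
$$
\E_Ae^{\psi'(z_n)}\leq1+C\int_{U'\cap B_{R_n}}e^{-\delta_0r}N^{-3/2}d\nu\leq1+Ce^{(\sigma-\delta_0)R_n}I(U,\KKK,\sigma)
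$$
for every $\sigma\geq\delta_0$. For $\sigma=\delta_0+sv_0/(7\tau)$ this is compatible with \eqref{eq:jensen} only if the integral is infinite.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:criterion} and~\ref{thm:AY}}

In Theorem~\ref{thm:criterion}, the implication (3)$\Rightarrow$(1) is clear and (1)$\Rightarrow$(2) is Lemma~\ref{lm:T}. Assume (2), and normalize the area to be one.

If $\mu$ is rational, then $P$ is defined over $\Q$. The absolute periods of $\omega$, and hence also the relative periods, then form a lattice in $\C$. So $X$ covers a torus with only one branch point, and its Veech group is a lattice by Gutkin-Judge~\cite{GJ}. It is of the first kind, with critical exponent $1$.

If $\mu$ is irrational, take $\KKK$ and $\sigma>\delta_0\geq1/2$ from Theorem~\ref{thm:div}. By Lemma~\ref{lm:conv}(1) no half disc is disjoint from all its images, so $\Gamma$ is of the first kind. By Lemma~\ref{lm:conv}(2) we have $\delta(\Gamma)\geq\sigma>\delta_0$. This proves Theorem~\ref{thm:criterion}.

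The Arnoux-Yoccoz surface lies in $\LLL$ and satisfies (1). Its Veech group is thus of the first kind, with critical exponent larger than $1/2$. It has no parabolic element by~\cite{HL} and is not cocompact, so it is not a lattice. Hence it is infinitely generated, and Theorem~\ref{thm:AY} is proved. \qed

\section{Application to quadratic differentials}

It remains to prove Theorem~\ref{thm:genus2}. Theorem~\ref{thm:criterion} covers the strata of dimension $6$, and we check that the smaller strata are covered by earlier work. We use freely that commensurable groups have the same limit set.

\begin{proof}[Proof of Theorem~\ref{thm:genus2}]
Let $q$ be the quadratic differential of $\phi$. In genus $2$ it is invariant under the hyperelliptic involution, and the quotient, a sphere with six punctures, has the same Veech group. So we may assume that $g=0$ and $n\leq6$, or that $g=1$ and $n\leq3$. All poles of $q$ are punctures. Forgetting a puncture at a zero of $q$ changes the Veech group only up to finite index. We call the remaining punctures, at regular points, \emph{marked points}.

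Let $(X,\omega)$ be the orientation cover, or the surface itself if $q$ is a square. Let $\Sigma\subset X$ consist of the zeros and the preimages of the punctures, and let $K$ be the trace field. A power of a lift of $\phi$ fixes $\Sigma$ pointwise, so it acts trivially on the kernel of $H^1(X,\Sigma;\R)\to H^1(X,\R)$. The proof of Lemma~\ref{lm:T} then shows that the tautological plane in $H^1(X,\Sigma;\R)$ is defined over $K$ (compare \cite[Theorem~9.4]{Mc2}). After applying an element of $\GL_2^+(\R)$, all periods relative to $\Sigma$ lie in $K+iK$. If $K=\Q$, the Veech group is a lattice by~\cite{GJ}.

Suppose that $K\neq\Q$. Then $q$ is not a square, and the anti-invariant cohomology of $X$ has dimension at least $2[K:\Q]\geq4$. This dimension equals $2g-2$ plus the number of singularities of odd order. Seven strata remain.

\emph{The strata $\QQQ(1,1,-1^6)$ and $\QQQ(1,1,1,-1^3)$.} There is no marked point, and Theorem~\ref{thm:criterion} applies.

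\emph{The strata $\QQQ(2,-1^6)$ and $\QQQ(2,1,-1^3)$.} Again there is no marked point. In these strata a Veech group with a hyperbolic element is of the first kind. This is McMullen's theorem~\cite{Mc2} for the first one, where $(X,\omega)\in\HHH(1,1)$, and a theorem of Lanneau and Nguyen~\cite{LN} for the second.

\emph{The strata $\QQQ(1,-1^5)$, $\QQQ(1,1,-1^2)$ and $\QQQ(3,-1^3)$.} Here $K$ is quadratic and there is at most one marked point. A surface with a hyperbolic element in $\HHH(2)$, or in the Prym locus of $\HHH(4)$, is a Veech surface~\cite{Mc1,Mc3}. This applies to the first and the third stratum. The second consists of double covers of the first~\cite{La}, and a power of $\phi$ descends to the quotient. So $(X,\omega)$ is a Veech surface in all three cases, and we are done if no point is marked.

Otherwise we argue as Hubert and Schmidt~\cite{HS} do for connection points. Let $p\in X$ lie over the marked point. Every sector at $p$ contains a segment from $p$ to a zero, since $X$ does not contain arbitrarily large immersed flat discs. The slope of such a segment lies in $K\cup\{\infty\}$. On a Veech surface with periods in $K+iK$ and $K$ quadratic, every such direction is parabolic \cite[Theorem~A.1]{Mc2}. In this direction $p$ and its image under the involution lie on saddle connections, so they are fixed by an affine multitwist. The parabolic fixed points of the Veech group of the marked surface are therefore dense in the circle.
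\end{proof}

\begin{Remark}\label{rk:hyp}
The argument stops at $3g-3+n=4$. The sphere with seven punctures carries the stratum $\QQQ(3,-1^7)$, that is $\HHH^{hyp}(4)$. There the holomorphic forms vanish to orders $0$, $2$ and $4$ at the zero. One has to use the coefficients $c_0$ and $c_2$, which gives $\kappa=4/5$ and $\delta_0=2/5$. Divergence at an exponent slightly above $2/5$ does not contradict Lemma~\ref{lm:conv}. We do not know whether Theorem~\ref{thm:criterion} holds in this component.
\end{Remark}

\end{document}
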